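\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\cP{\mathcal{P}}
\newcommand\cS{\mathcal{S}}
\newcommand\cL{\mathcal{L}}
\newcommand\St{\mathrm{St}}
\newcommand\Spin{\mathrm{Spin}}
\newcommand\Tor{\mathrm{Tor}}
\newcommand\tp{\mathrm{top}}

\begin{document}

\begin{abstract}
We prove that the scissors congruence groups of the spheres $S^5$ and $S^6$ are uniquely divisible, a property previously known for spheres only up to dimension four. The main step uses the building of the split group $E_7$ to carry the relevant homology classes of $SO(6)$ into the stable range for unitary groups.
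\end{abstract}

\title[Spherical scissors congruence in dimensions five and six]{Rationality of spherical scissors congruence groups in dimensions five and six}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

The aim of this paper is to show that the scissors congruence groups $\cP(S^5)$ and $\cP(S^6)$ are rational vector spaces. In geometric terms, a polytope in either sphere can be cut into any prescribed number of mutually scissors congruent pieces, and these pieces are determined up to scissors congruence.

In Euclidean space the corresponding statement is classical in every dimension, and its proof relies on dilations, which the sphere lacks. Reflections still allow us to halve a spherical polytope, but division by three is already hard. The groups $\cP(S^1)$ and $\cP(S^2)$ are copies of $\R$. The case of $S^3$ was settled through work of Dupont, Sah, Parry, B\"okstedt and Brun \cite{DS,DPS,BBD}, and that of $S^4$ follows from it. The general question has been studied since \cite{Sah79,DS}, and is recorded as open in the introduction to \cite{Mal}. As far as we know, no case beyond dimension four had been decided. We decide the next two; spheres of dimension at least seven remain out of reach.

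To see where the difficulty lies, write $\cS_n$ for the quotient of $\cP(S^{n-1})$ by suspensions. Dupont's description of this group in terms of the Steinberg module \cite{Dup82} gives a map
\[
 \pi_*\colon H_{n-1}(SO(n),\Z/\ell)\to \cS_n/\ell
\]
on the homology of the discrete group $SO(n)$. For $n$ even and $\ell$ odd, Milnor's conjecture \cite{Mil} predicts that the source is zero. Theorems of Suslin and Karoubi \cite{Sus,Kar} confirm the conjecture stably for several families of groups. However, $\pi_*$ changes sign under reflections, like the Euler class, so it does not survive the passage to $SO(n+1)$. For $n=4$, one escapes through the isomorphism $\Spin(4)\cong SU(2)\times SU(2)$. For $n=6$, the isomorphism $\Spin(6)\cong SU(4)$ turns the Euler class into the stable class $c_3$. But we need homology in degrees $5$ and $6$, which lie beyond the known stable range for $U(4)$.

We get round this by using the chain of root systems $A_5\subset D_6\subset E_7$. Up to finite covers, the split real groups of these types have maximal compact subgroups
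\[
 SO(6)\subset SO(6)\times SO(6)\subset SU(8),
\]
a chain familiar from supergravity \cite{CJ}. The map $\pi_*$ comes from a cocycle on the building of type $A_5$, and we try to extend this cocycle equivariantly to the building of type $E_7$. There is one obstruction for each node which can be added to $A_5$. For the right copy of $A_5$, neither node produces $A_6$, so the group $SO(7)$ which kills the Euler class never appears. The only serious obstruction then comes from $D_6$. It vanishes because a maximal isotropic subspace of $\R^{6,6}$ has two projections to $\R^6$, which induce the same metric but need not induce the same orientation. Thus $2\pi_*$ factors through the homology of $SU(8)$, where degrees $5$ and $6$ are stable.

The paper has two sections. Section \ref{steinbergsn} sets up cocycles on buildings and recalls what we need about scissors congruence. Lemma \ref{reductionlemma} reduces the problem to the group $\cS_6$, and Lemma \ref{ontolemma} shows that the homology of $\Spin(6)$ accounts for any torsion or failure of divisibility in that group.

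The new construction is in Section \ref{mainsn}, where Proposition \ref{cocycleprop} gives the cocycle on the building of type $E_7$. Proposition \ref{unitaryprop} compares the discrete and topological homology of $U(8)$, by reduction to theorems of Sah and Karoubi. These combine to give the main result, Theorem \ref{mainthm}, whose geometric consequences appear in Corollary \ref{geomcor}.

\subsection*{Notation}

Groups carry the discrete topology, and we write $G^{\tp}$ for a Lie group $G$, or a union of Lie groups, with its usual topology. The groups $O(n)$, $U(n)$ and $\Spin(n)$ are the compact forms. Complexes are graded homologically, and $X[k]$ is the shift which moves degree $0$ to degree $k$. We call an abelian group \emph{negligible} if it is killed by a single power of $2$.

\tableofcontents

\section{Steinberg modules and scissors congruence}\label{steinbergsn}

\subsection{Cocycles on buildings}

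Let $\Delta$ be a spherical building with an ordered set $S$ of types; we refer to \cite{AB} for the terminology.

\begin{definition}
For $I\subset S$, let $\St_I$ be the group of finitely supported integer-valued functions on the chambers of $\Delta$ which sum to zero over every residue of type $\{i\}$, for all $i\in I$. For a residue $R$ of type $I$, the Steinberg module $\St(R)\subset\St_I$ consists of the functions supported on $R$, so that $\St_I=\bigoplus_R\St(R)$.

Define a chain complex by
\[
 C_k(\Delta):=\bigoplus_{|I|=k}\St_I,
\]
with differential the alternating sum of the inclusions $\St_I\subset\St_{I\setminus\{i\}}$.
\end{definition}

The following is a standard form of the Solomon--Tits theorem.

\begin{lemma}
The complex $C_\bullet(\Delta)$ is a resolution of $\Z$, augmented by summing over all chambers.
\end{lemma}
\begin{proof}
For $I'\subset I\subset S$, let $D_{I,I'}$ be the free abelian group on the residues of type $I'$, placed in degree $|I|-|I'|$. With the usual signs, these groups form a double complex. One differential adds an element of $I$ to $I'$, sending each residue to the residue containing it. The other deletes an element of $I\setminus I'$ from $I$, acting as the identity on residues.

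For fixed $I$, we obtain the sum of the augmented simplicial chain complexes of the residues of type $I$. By \cite[Theorem 4.73]{AB}, its homology is $\St_I$, in degree $|I|$. The total complex is therefore quasi-isomorphic to $C_\bullet(\Delta)$. For fixed $I'$, we obtain a cube of identity maps. This is acyclic unless $I'=S$, when it is $\Z$ in degree $0$. Thus $C_\bullet(\Delta)$ has homology $\Z$ in degree $0$ only, and summation maps this onto $\Z$.
\end{proof}

\begin{definition}\label{cocycledef}
Suppose that a group $\Gamma$ acts on $\Delta$, preserving types. A \emph{$k$-cocycle} with values in an abelian group $A$ is a $\Gamma$-invariant homomorphism $c\colon C_k(\Delta)\to A$ which vanishes on boundaries. It defines a map
\[
 \Z\otimes^{\mathbf L}_{\Z\Gamma}\Z\simeq \Z\otimes^{\mathbf L}_{\Z\Gamma}C_\bullet(\Delta)\to A[k],
\]
and hence, for any abelian group $\Lambda$, maps
\[
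 c_*\colon H_d(\Gamma,\Lambda)\to\Tor_{d-k}(A,\Lambda).
\]
\end{definition}

\begin{remark}\label{residuermk}
If a subgroup $\Gamma'\subset\Gamma$ preserves a residue $R$, then the inclusion $C_\bullet(R)\subset C_\bullet(\Delta)$ is a $\Gamma'$-equivariant map of resolutions. The restriction of $c_*$ to $H_d(\Gamma',\Lambda)$ is therefore induced by the restriction of $c$ to $C_k(R)$. In particular, it is zero if $R$ has rank less than $k$.
\end{remark}

\subsection{Spherical polytopes}

The group $\cP(S^{n-1})$ is generated by classes $[P]$ of top-dimensional polytopes in $S^{n-1}$. The relations are $[gP]=[P]$ for $g\in O(n)$, and $[P\cup P']=[P]+[P']$ when $P$ and $P'$ have disjoint interiors. Taking the join with the poles defines the suspension $\Sigma\colon\cP(S^{n-2})\to\cP(S^{n-1})$.

\begin{definition}
Write $\Delta_n$ for the building of proper non-zero subspaces of $\R^n$, and $\St_n$ for its Steinberg module $C_{n-1}(\Delta_n)$. Set
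\[
 \cS_n:=H_0(O(n),\St_n\otimes\det),
\]
and let $\pi\colon\St_n\to\cS_n$ be the projection.
\end{definition}

Thus $\pi(gx)=\det(g)\pi(x)$ for $g\in O(n)$. In particular, $\pi$ is an $(n-1)$-cocycle for $SO(n)$.

We use the following known facts, for which \cite{Dup01} is a general reference. Throughout, $n\ge 2$.
\begin{enumerate}
\item[(P1)] The cokernel of $\Sigma\colon\cP(S^{n-2})\to\cP(S^{n-1})$ is $\cS_n$ \cite{Dup82}.
\item[(P2)] The group $\cP(S^{n-1})$ is $2$-divisible \cite{Sah79}.
\item[(P3)] Length identifies $\cP(S^1)$ with $\R$, and $\cP(S^3)$ is uniquely divisible \cite{DPS,BBD}.
\item[(P4)] For $1\le k\le n-2$, there is a Dehn invariant
\[
 D_k\colon\cP(S^{n-1})\to\cP(S^{k-1})\otimes\cS_{n-k},
\]
sending a simplex to $\sum_F[F]\otimes[\mathrm{link}(F)]$, where $F$ runs over the faces of dimension $k-1$ \cite{Sah79}.
\end{enumerate}

For odd $n\ge3$, the element $-1\in O(n)$ shows that $2$ kills $\cS_n$, so $\cS_n=0$ by (P1) and (P2). It follows that $\cP(S^2)=\Sigma\cP(S^1)$ is divisible. By (P3), the group $\cS_2$ is divisible. The group $\cS_4$ is uniquely divisible, being the quotient of $\cP(S^3)$ by a divisible subgroup.

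\begin{lemma}\label{reductionlemma}
If $\cS_6$ is uniquely divisible, then so are $\cP(S^5)$ and $\cP(S^6)$.
\end{lemma}
\begin{proof}
Take $n\in\{6,7\}$, and filter $\cP(S^{n-1})$ by the subgroups
\[
 F_j:=\Sigma^{n-j}\cP(S^{j-1}),\qquad 2\le j\le n.
\]
Volume shows that $F_2\cong\R$. For $3\le j\le n$, the group $\cS_j$ is uniquely divisible and surjects onto $F_j/F_{j-1}$. It suffices to show that this surjection is injective, which is clear for $j=n$.

For $j<n$, put $k=n-j$, and triangulate $\Sigma^kP=S^{k-1}*P$ as a join. The link in $\Sigma^kP$ of a $(k-1)$-simplex of the triangulation is a suspension, unless that simplex lies in $S^{k-1}$. Hence
\[
 D_k(\Sigma^k[P])=[S^{k-1}]\otimes[P]\in\cP(S^{k-1})\otimes\cS_j.
\]
In particular, $D_k$ kills $F_{j-1}$. Since $S^{k-1}$ has non-zero volume and $\cS_j$ is torsion-free, the map $x\mapsto[S^{k-1}]\otimes x$ is injective on $\cS_j$.
\end{proof}

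\subsection{Homology of $\Spin(6)$}

The filtration in the next proof is the one underlying the Dehn complex; compare \cite{Dup82,CZ}.

\begin{lemma}\label{ontolemma}
For a torsion abelian group $\Lambda$ and $d\in\{5,6\}$, the cokernel of
\[
 \pi_*\colon H_d(\Spin(6),\Lambda)\to\Tor_{d-5}(\cS_6,\Lambda)
\]
is negligible.
\end{lemma}
\begin{proof}
Let $Q_n$ be the bar complex computing $H_*(O(n),\St_n\otimes\det)$. It is a non-negatively graded complex of free abelian groups with $H_0Q_n=\cS_n$. The complex
\[
 X:=\Z\otimes^{\mathbf L}_{\Z O(6)}(C_\bullet(\Delta_6)\otimes\det)
\]
computes $H_*(O(6),\det)$, and we filter it by degree in $C_\bullet$. The types of residues of $\Delta_6$ correspond to compositions $6=n_1+\dots+n_r$. The group $O(6)$ is transitive on the residues of each type, with stabiliser $\prod_iO(n_i)$. By Shapiro's lemma, the associated graded of $X$ is the sum of the pieces
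\[
 (Q_{n_1}\otimes\dots\otimes Q_{n_r})[6-r].
\]
Those with $r\ge2$ make up a subcomplex $X'$, with quotient $Q_6[5]$.

If some $n_i$ is odd, then the central element $-1\in O(n_i)$ acts by $-1$ on the coefficients. The homology of that piece tensored with $\Lambda$ is then killed by $2$.

The remaining compositions with $r\ge 2$ are $(2,4)$, $(4,2)$ and $(2,2,2)$. Since $\cS_2$ and $\cS_4$ are divisible, $Q_2\otimes\Z/\ell$ and $Q_4\otimes\Z/\ell$ have homology only in degrees $\ge1$, for every prime $\ell$. By the K\"unneth formula, these three pieces have mod $\ell$ homology only in degrees $\ge(6-r)+r=6$. Extensions and filtered colimits give the same bound for coefficients in $\Lambda$.

Thus $H_j(X'\otimes\Lambda)$ is negligible for $j\le5$, and the map
\[
 H_d(O(6),\Lambda\otimes\det)\to H_{d-5}(Q_6\otimes\Lambda)
\]
has negligible cokernel for $d\le6$. For $d\in\{5,6\}$, the target surjects onto $\Tor_{d-5}(\cS_6,\Lambda)$, by universal coefficients. Finally, both maps
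\[
 H_d(\Spin(6),\Lambda)\to H_d(SO(6),\Lambda)\to H_d(O(6),\Lambda\otimes\det)
\]
have negligible cokernel, by the Hochschild--Serre spectral sequence and by transfer, respectively. The composite of all these maps is $\pi_*$.
\end{proof}

\section{Unique divisibility in dimensions five and six}\label{mainsn}

\subsection{The building of type $E_7$}

Let $G$ be the group of real points of the split simply connected group of type $E_7$, with a split maximal torus and a Borel subgroup $B$ containing it. Let $\Delta$ be its building, with chambers $G/B$. We number the simple roots as in \cite{Bou}, so that the Dynkin diagram is the path
\[
 1-3-4-5-6-7
\]
with the node $2$ joined to $4$.

The fixed group $K$ of the Chevalley involution is a maximal compact subgroup of $G$. It is connected, with universal cover $SU(8)$. The group $M:=K\cap B$ consists of the elements of order at most $2$ in the torus.

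For a set $I$ of nodes, write $R_I$ for the residue of type $I$ containing the chamber $B$. Write $G_I$ for the subgroup generated by the root groups of $\pm\alpha_i$ for $i\in I$, and set $K_I:=K\cap G_I$. By the Iwasawa decomposition, $K$ is transitive on the chambers of $\Delta$, and $K_I$ is transitive on those of $R_I$. Hence $K$ is transitive on residues of type $I$, and the stabiliser of $R_I$ in $K$ is $K_IM$.

\begin{definition}
Set $J:=\{2,4,5,6,7\}$ and $J':=\{3,4,5,6,7\}$, both of type $A_5$. Their union $D$ is of type $D_6$.
\end{definition}

We will need an explicit model for $R_D$. The group $G_D=\Spin(6,6)$ acts on $\R^6\oplus\R^6$, preserving the form $|w|^2-|w'|^2$. We choose coordinates in which $K_D$ has image $SO(6)\times SO(6)$, and in which the maximal isotropic subspace preserved by $G_J$ is the diagonal. Write $p$ and $p'$ for the two projections to $\R^6$. Both are injective on isotropic subspaces.

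The maximal isotropic subspaces are the graphs of the elements $g\in O(6)$. They fall into two families $\cL^+$ and $\cL^-$, according to the sign of $\det g$. A chamber of $R_D$ is a flag $L_1\subset\dots\subset L_5$ of isotropic subspaces with $\dim L_i=i$, and $L_5$ lies in exactly one member of each family. The residues of type $J$ in $R_D$ are the buildings of the spaces $L\in\cL^+$, and those of type $J'$ are the buildings of the spaces $L\in\cL^-$.

Applying $p$ to the diagonal identifies $R_J$ with $\Delta_6$, and identifies $K_J\subset G_J$ with $SO(6)\subset SL_6(\R)$.

\begin{lemma}\label{orientlemma}
The stabiliser of $R_J$ in $K$ acts on $\Delta_6$ by elements of $SO(6)$.
\end{lemma}
\begin{proof}
It suffices to consider $t\in M$. Conjugation by $t$ fixes the torus of $G_J$ and multiplies the root group of $\alpha$ by $\alpha(t)=\pm1$. In an orthonormal basis of weight vectors, $t$ thus acts on $\Delta_6$ as a diagonal matrix with entries $d_i=\pm1$. The successive ratios $d_i/d_{i+1}$ are the values at $t$ of $\alpha_7,\alpha_6,\alpha_5,\alpha_4,\alpha_2$. The determinant is therefore
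\[
 (d_1/d_2)(d_3/d_4)(d_5/d_6)=\alpha_7(t)\alpha_5(t)\alpha_2(t).
\]
In terms of the fundamental weights,
\[
 \alpha_2+\alpha_5+\alpha_7=2(\varpi_2-\varpi_4+\varpi_5-\varpi_6+\varpi_7).
\]
The $\varpi_i$ are characters of the torus because the group is simply connected. Since $t^2=1$, the determinant is $1$.
\end{proof}

\begin{definition}
By Lemma \ref{orientlemma}, the map $\pi\colon\St(R_J)\to\cS_6$ extends uniquely to a $K$-invariant homomorphism $\pi_K\colon\St_J\to\cS_6$. Define
\[
 \theta\colon C_5(\Delta)\to\cS_6
\]
to be $2\pi_K$ on the summand $\St_J$, and $0$ on all the other summands.
\end{definition}

\begin{proposition}\label{cocycleprop}
The homomorphism $\theta$ is a $5$-cocycle for $K$.
\end{proposition}
\begin{proof}
The boundary of an element of $\St_I$ with $|I|=6$ has a component in $\St_J$ only if $I\supset J$. Thus we need only consider $I=J\cup\{1\}$ and $I=D$. By $K$-invariance, it suffices to show in each case that $2\pi_K$ vanishes on $\St(R_I)\subset\St_J$.

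For $I=J\cup\{1\}$, the residue is the product $R_J\times R_{\{1\}}$, and its Steinberg module is $\St(R_J)\otimes\St(R_{\{1\}})$. The group $K_{\{1\}}$ acts trivially on the first factor, and transitively on the chambers of the second. Hence $\St(R_I)$ is spanned by the elements $kx-x$, for $x\in\St(R_J)$ and $k\in K_{\{1\}}$. These are killed by $\pi_K$.

Now take $\phi\in\St(R_D)$. Since $\phi$ lies in both $\St_J$ and $\St_{J'}$, it has two decompositions
\begin{equation}\label{twodecomp}
 \phi=\sum_{L\in\cL^+}\phi_L=\sum_{L\in\cL^-}\phi_L,
\end{equation}
with $\phi_L$ in the Steinberg module of $L$. The projections $p$ and $p'$ send chambers of $R_D$ to chambers of $\Delta_6$, and we extend them linearly to maps $p_*$ and $p'_*$. Both restrict to isomorphisms on each $L$, so $p_*\phi_L$ and $p'_*\phi_L$ lie in $\St_6$. Set
\[
 a_\pm:=\sum_{L\in\cL^\pm}\pi(p_*\phi_L).
\]

If $L\in\cL^+$ is the graph of $g$, then $(1,g)$ lies in the image of $K_D$. This element carries the diagonal to $L$ and leaves $p$ unchanged, so $\pi_K(\phi_L)=\pi(p_*\phi_L)$. Therefore $\pi_K(\phi)=a_+$.

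Applying $\pi p_*$ to \eqref{twodecomp} gives $a_+=a_-$. On the other hand, $p'=gp$ on the graph $L$ of any $g\in O(6)$, so
\[
 \pi(p'_*\phi_L)=\det(g)\,\pi(p_*\phi_L).
\]
Applying $\pi p'_*$ to \eqref{twodecomp} thus gives $a_+=-a_-$. Hence $2\pi_K(\phi)=2a_+=0$.
\end{proof}

\begin{corollary}\label{factorcor}
There is a continuous homomorphism $\iota\colon\Spin(6)\to SU(8)$ such that, for all $d$ and $\Lambda$, the map
\[
 2\pi_*\colon H_d(\Spin(6),\Lambda)\to\Tor_{d-5}(\cS_6,\Lambda)
\]
factors through $\iota_*\colon H_d(\Spin(6),\Lambda)\to H_d(SU(8),\Lambda)$.
\end{corollary}
\begin{proof}
Let $\iota$ be the lift of $K_J\subset K$ to universal covers. The restriction of $\theta$ to $C_5(R_J)$ is $2\pi$, so $\theta_*\iota_*=2\pi_*$ by Remark \ref{residuermk}.
\end{proof}

\subsection{Unitary groups with torsion coefficients}

Write $U:=\bigcup_pU(p)$, $\Gamma_q:=\bigcup_pU(p,q)$ and $\Gamma_\infty:=\bigcup_q\Gamma_q$. We use two known theorems.
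\begin{enumerate}
\item[(U1)] The map $H_d(U(n),\Z)\to H_d(U(n+1),\Z)$ is surjective for $d\le n$ and bijective for $d<n$ \cite{Sah86}. The same then holds for any constant coefficients.
\item[(U2)] The map $B\Gamma_\infty\to B\Gamma_\infty^{\tp}$ is an isomorphism on homology with finite coefficients.
\end{enumerate}
The second is the homological form of Karoubi's comparison \cite{Kar} between the algebraic and topological hermitian $K$-groups, with finite coefficients, of $\C$ equipped with complex conjugation. It rests on Suslin's theorem for $GL(\C)$ \cite{Sus}.

To use (U2), we have to compare definite and indefinite unitary groups. The following argument is close in spirit to the comparison of $O(n)$ with the Lorentz group in \cite{BBD}.

\begin{lemma}\label{gramlemma}
For each finite $q$, the natural map
\[
 BU\to B\Gamma_q\times^h_{B\Gamma_q^{\tp}}BU^{\tp}
\]
to the homotopy fibre product is an isomorphism on integral homology.
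\end{lemma}
\begin{proof}
Write $\Gamma=\Gamma_q$, acting on $W=\C^\infty\oplus\C^q$ with a hermitian form which is positive on the first summand and negative on the second. Let $F$ be the space of linear maps $v\colon\C^q\to W$ for which the pulled-back form is negative definite. It deformation retracts equivariantly onto $\Gamma^{\tp}/U^{\tp}$, the subspace where that form is $-|\cdot|^2$. The homotopy fibre product is thus the homotopy quotient of $F$ by the discrete group $\Gamma$.

Let $F_\bullet$ be the semi-simplicial set of tuples $(v_0,\dots,v_k)$ whose convex hull lies in $F$. Since $F$ is an increasing union of open subsets of finite-dimensional vector spaces, these affine simplices compute its homology.

For any such tuple, the span $N$ of the images of the $v_i$ contains a maximal negative subspace. Hence $N$ is non-degenerate and $N^\perp$ is positive definite. By Witt's theorem, the orbit of the tuple is determined by the pulled-back form on $(\C^q)^{k+1}$. Thus $Y_k:=F_k/\Gamma$ is the set of hermitian forms $h$ on $(\C^q)^{k+1}$ which have negative index $q$ and satisfy
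\[
 h(t_0x,\dots,t_kx)<0
\]
for all $x\ne0$ and all $t$ in the standard $k$-simplex.

The stabiliser of the tuple is the union of the groups $U(E)$, for finite-dimensional subspaces $E\subset N^\perp$. Any isometry $E\cong\C^{\dim E}$ induces a map $H_*(U(E))\to H_*(U)$. This is independent of the choice, because inner automorphisms act trivially on homology. In the colimit, we obtain an identification of the homology of the stabiliser with $H_*(U)$, compatible with conjugation and with inclusions of stabilisers. The equivariant homology spectral sequence therefore has
\[
 E^2_{k,j}=H_k(Y_\bullet,H_j(U)),
\]
and it remains to show that $Y_\bullet$ is acyclic.

Take a reduced $k$-cycle $z$ on $Y_\bullet$, and choose $a>0$ such that
\begin{equation}\label{negbound}
 h(t_0x,\dots,t_kx)\le-2a|x|^2
\end{equation}
for all $x$ and $t$, and all the forms $h$ occurring in $z$. Barycentric subdivision of affine chains is equivariant, as is its usual homotopy to the identity, so both descend to $Y_\bullet$. Subdivision preserves \eqref{negbound}, and repeated subdivision makes the forms uniformly small on the subspace
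\[
 Z:=\Bigl\{\xi=(x_0,\dots,x_k)\ :\ \sum x_i=0\Bigr\}.
\]
We may therefore assume that $h^+:=h+a|\cdot|^2$ is positive definite on $Z$, for every $h$ occurring in $z$.

For $0\le j\le k$, consider the form on $(\C^q)^{k+2}$ given by
\[
 (x_0,\dots,x_j,y_j,\dots,y_k)\mapsto h(x_0,\dots,x_{j-1},x_j+y_j,y_{j+1},\dots,y_k)+a\sum_{i\ge j}|y_i|^2.
\]
It satisfies the negativity condition by \eqref{negbound}. Its negative index is at most that of $h$, so it lies in $Y_{k+1}$. These forms are the simplices of the usual prism operator. They show that $z$ is homologous to the cycle $z^+$ obtained by replacing each $h$ with $h^+$.

Finally, write $s(\xi)=\sum x_i$. Choose $c>0$ so large that $h^++c|s|^2$ is positive definite for every $h^+$ occurring in $z^+$. Define a form on $\C^q\oplus(\C^q)^{k+1}$ by
\begin{align*}
 Ch^+(y,\xi)&:=h^+(\xi)+c|s(\xi)|^2-c^{-1}|y+cs(\xi)|^2\\
 &\phantom{:}=h^+(\xi)-2\,\mathrm{Re}\langle y,s(\xi)\rangle-c^{-1}|y|^2.
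\end{align*}
The first expression shows that its negative index is $q$. The second shows that it satisfies the negativity condition, so $Ch^+\in Y_{k+1}$. Its zeroth face is $h^+$, and its other faces are obtained by applying $C$ to the faces of $h^+$. Thus $C$ is a cone operator with apex $-c^{-1}|y|^2$, and $z^+$ is the boundary of $Cz^+$.
\end{proof}

\begin{proposition}\label{unitaryprop}
For a torsion abelian group $\Lambda$ and $d\le7$, the map
\[
 H_d(U(8),\Lambda)\to H_d(BU(8)^{\tp},\Lambda)
\]
is injective, and the kernel of $H_d(SU(8),\Lambda)\to H_d(BSU(8)^{\tp},\Lambda)$ is negligible.
\end{proposition}
\begin{proof}
Taking the colimit over $q$ in Lemma \ref{gramlemma} gives a homology isomorphism
\[
 BU\to P:=B\Gamma_\infty\times^h_{B\Gamma_\infty^{\tp}}BU^{\tp}.
\]
Since $B\Gamma_\infty^{\tp}$ is simply connected, (U2) implies that the homotopy fibre of $B\Gamma_\infty\to B\Gamma_\infty^{\tp}$ is acyclic modulo every prime. This is also the homotopy fibre of $P\to BU^{\tp}$. Hence
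\[
 H_*(U,\Lambda)\cong H_*(BU^{\tp},\Lambda).
\]
By (U1), we have $H_d(U(8),\Lambda)\cong H_d(U,\Lambda)$ for $d\le7$, which gives the first statement.

For the second, $SU(8)$ is a direct factor of $SU(8)\times U(1)$, which is a central extension of $U(8)$ by a group of order $8$. The Hochschild--Serre spectral sequence then shows that $8^d$ kills the kernel of $H_d(SU(8),\Lambda)\to H_d(U(8),\Lambda)$.
\end{proof}

\subsection{Divisibility and torsion}

\begin{lemma}\label{imagelemma}
For a torsion abelian group $\Lambda$ and $d\in\{5,6\}$, the image of
\[
 \pi_*\colon H_d(\Spin(6),\Lambda)\to\Tor_{d-5}(\cS_6,\Lambda)
\]
is negligible.
\end{lemma}
\begin{proof}
Let $T\subset\Spin(6)\cong SU(4)$ be a maximal torus. As an abstract group, it is the sum of $(\Q/\Z)^3$ and a rational vector space, and
\[
 H_*(T,\Lambda)\cong H_*(BT^{\tp},\Lambda)
\]
by \cite{Mil}. The map $H_*(BT^{\tp},\Z)\to H_*(BSU(4)^{\tp},\Z)$ is a surjection of free abelian groups, so it remains surjective with coefficients in $\Lambda$.

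Any class in $H_d(\Spin(6),\Lambda)$ can thus be written as $y_0+y_1$, where $y_0$ comes from $H_d(T,\Lambda)$ and $y_1$ maps to zero in $H_d(B\Spin(6)^{\tp},\Lambda)$. Since $T$ preserves a plane in $\R^6$, it preserves a residue of rank $4$ in $\Delta_6$. Hence $\pi_*y_0=0$, by Remark \ref{residuermk}.

Because $\iota$ is continuous, $\iota_*y_1$ lies in the negligible kernel of Proposition \ref{unitaryprop}. By Corollary \ref{factorcor}, the element $\pi_*y_1$ is therefore killed by a fixed power of $2$.
\end{proof}

\begin{theorem}\label{mainthm}
The scissors congruence groups $\cP(S^5)$ and $\cP(S^6)$ are uniquely divisible.
\end{theorem}
\begin{proof}
Lemmas \ref{ontolemma} and \ref{imagelemma} show that $\cS_6\otimes\Lambda$ and $\Tor_1(\cS_6,\Lambda)$ are negligible for every torsion abelian group $\Lambda$.

Taking $\Lambda=\Z/\ell$ for an odd prime $\ell$, we find that $\cS_6/\ell=0$. Since $\cS_6$ is $2$-divisible by (P1) and (P2), it is divisible.

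Taking $\Lambda=\Q/\Z$, we find that the torsion subgroup of $\cS_6$ has finite exponent. But the torsion subgroup of a divisible group is divisible, so it is zero. Thus $\cS_6$ is uniquely divisible, and Lemma \ref{reductionlemma} completes the proof.
\end{proof}

\begin{corollary}\label{geomcor}
Take $n\in\{5,6\}$ and an integer $k\ge2$.
\begin{enumerate}
\item Every polytope $P\subset S^n$ can be cut into $k$ mutually scissors congruent polytopes. Their scissors congruence class depends only on $k$ and the class of $P$.
\item Any two fundamental polytopes for subgroups of $O(n+1)$ of order $k$ are scissors congruent.
\end{enumerate}
\end{corollary}
\begin{proof}
We use two standard facts from \cite[Chapter 1]{Sah79}. Finite disjoint unions of polytopes with the same class in $\cP(S^n)$ are scissors congruent (Zylev's theorem). Moreover, every class whose volume lies strictly between $0$ and that of $S^n$ is the class of a polytope.

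By Theorem \ref{mainthm}, there is a unique class $[P]/k$, and we represent it by a polytope $Q$. A scissors congruence between $P$ and $k$ copies of $Q$ then gives the dissection in (1). In (2), both polytopes have class $[S^n]/k$.
\end{proof}

\begin{remark}
For odd primes $\ell$, the divisibility of $\cS_6$ and the filtration in Lemma \ref{ontolemma} also give
\[
 H_d(O(6),\Z/\ell\otimes\det)=0\qquad(d\le5).
\]
This agrees with Milnor's conjecture, since the corresponding topological groups begin in degree $6$, with the dual of the Euler class.
\end{remark}

\subsection{Other dimensions}

The relation used in Proposition \ref{cocycleprop} makes sense for $\R^{n,n}$ with any even $n$, and suggests extending the cocycle $\pi$ from $A_{n-1}$ to the diagram $E_{n+1}$. For $n\ge8$, however, this diagram is no longer of finite type. The group replacing $K$ is then infinite-dimensional, and we know no analogue of Proposition \ref{unitaryprop} for it. Our argument therefore does not decide whether $\cP(S^k)$ is rational for $k\ge7$.

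Nor does it cover hyperbolic $5$-space. We have used compactness of $K$ to obtain transitivity on chambers, and definiteness of the form on $\R^6$ to identify maximal isotropic subspaces with graphs. Both fail for $O(5,1)$.

\end{document}
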